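\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\def\g{\mathfrak g}
\def\fa{\mathfrak a}
\def\fc{\mathfrak c}
\def\fl{\mathfrak l}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\gl{\mathfrak{gl}}
\def\bz{{\bar0}}
\def\bo{{\bar1}}
\def\cN{\mathcal N}
\def\cV{\mathcal V}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Support varieties for modular Lie superalgebras]{Support varieties for modular Lie superalgebras and finite $W$-superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be any finite-dimensional restricted Lie superalgebra in odd characteristic $p$. We prove that the spectrum of its restricted cohomology is homeomorphic to the variety of commuting pairs $(x_0,x_1)\in\g_\bz\times\g_\bo$ with $x_0^{[p]}+x_1^2=0$. The support of a module with any $p$-character is given by a rank condition on such pairs. This yields the tensor product formula and the classification of thick tensor ideals. For a basic Lie superalgebra we show that the support variety of the reduced $W$-superalgebra $U_\chi(\g,e)$ consists exactly of the pairs centralizing $e$. For $\gl(m|n)$ we compute the variety attached to every central character, in terms of weights of $\mathfrak{sl}_p(\mathbb C)$.
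\end{abstract}
\maketitle

\section*{Introduction}

\subsection{} The support variety of a module over a restricted Lie algebra $\g$ is a cone which measures how far the module is from being projective. It is defined by cohomology, but by the work of Friedlander--Parshall \cite{FP1,FP3}, Jantzen \cite{J} and Suslin--Friedlander--Bendel \cite{SFB} it can be computed by linear algebra. Its nonzero points are the elements $x$ with $x^{[p]}=0$ on which the module is not free.

This theory underlies Premet's proof of the Kac--Weisfeiler conjecture \cite{P1} and his construction of finite $W$-algebras \cite{P4}. For reductive $\g$, Premet showed that the supports of the modules with $p$-character $\chi$ fill out the restricted nullcone of the stabilizer of $\chi$ \cite{P2,P3}. Gordon--Premet \cite{GP} treated the individual blocks, and Nakano--Parshall--Vella \cite{NPV} computed the supports of Weyl modules.

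\subsection{} When Wang and Zhao \cite{WZ} began the modular representation theory of basic Lie superalgebras, they pointed out that no such theory was available, and they worked around it with a method of Skryabin. Zeng and Shu \cite{ZS} followed the same route to the PBW theorem for finite $W$-superalgebras, which describes $U_\chi(\g,e)$ in terms of the centralizer $\g^e$. Recent results on complex $W$-superalgebras of type $A$ can be found in \cite{ChW,LP}.

Drupieski \cite{Dr} proved that the cohomology of a restricted Lie superalgebra is finitely generated. Drupieski and Kujawa \cite{DK1,DK2,DK3} then proposed a description of its spectrum and of support varieties by one-parameter subgroups. They proved it in the unipotent case, and for $\gl(m|n)$ they obtained a finite surjective morphism from the spectrum to the expected variety. Benson, Iyengar, Krause and Pevtsova \cite{B1,B2,B3} proved detection and stratification theorems for unipotent finite supergroup schemes. The non-restricted enveloping algebra is treated in \cite{DK4}.

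To our knowledge the restricted problem has remained open in general, even for $\gl(m|n)$. The classical reduction to Borel subalgebras does not apply, because an odd element with nonzero semisimple square lies in no Borel subalgebra.

\subsection{} In this paper we solve the problem for all restricted Lie superalgebras and all $p$-characters, and apply the solution to $W$-superalgebras. Put
$$\cN(\g)=\{x=(x_0,x_1)\in\g_\bz\times\g_\bo\mid [x_0,x_1]=0,\ x_0^{[p]}+x_1^2=0\}.$$
The group $k^\times$ acts by $t\cdot x=(t^2x_0,t^px_1)$. A \emph{cone} is a stable subset containing $0$, and $\mathbb PY$ is the weighted projective scheme of a closed cone $Y$. For a finite-dimensional $U_\chi(\g)$-module $M$ and $x\in\cN(\g)$, put $u=x_0-\chi(x_0)$ and $v=x_1$. The operator
\begin{equation}\label{matrix}
\partial=\begin{pmatrix}v&u\\u^{p-1}&-v\end{pmatrix}
\end{equation}
on $M\oplus M$ has square zero. Let $h_x(M)$ be its homology, and set
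$$\cV(M)=\{0\}\cup\{x\in\cN(\g)\mid h_x(M)\ne0\},\qquad \cV(\chi)=\bigcup_M\cV(M).$$
Write $|\g|$ for the spectrum of the restricted cohomology and $|\g|_M$ for the cohomological support of $M$ (see \S\ref{coh}).

\begin{theorem}\label{A}
Let $\g$ be a finite-dimensional restricted Lie superalgebra, and let $M$, $M'$ be finite-dimensional modules with $p$-characters $\chi$, $\chi'$.
\begin{itemize}
\item[(1)] There is a natural homeomorphism $\Psi:\cN(\g)\to|\g|$.
\item[(2)] $\Psi(\cV(M))=|\g|_M$. The module $M$ is projective if and only if $\cV(M)=0$, and its complexity is $\dim\cV(M)$.
\item[(3)] $\cV(M\otimes M')=\cV(M)\cap\cV(M')$.
\item[(4)] Taking supports gives a bijection from the thick subcategories of the stable category of $U_\chi(\g)$ that are closed under tensoring with restricted modules, onto the specialization-closed subsets of $\mathbb P\cV(\chi)$.
\end{itemize}
\end{theorem}

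For $\chi=0$, part (4) identifies the Balmer spectrum with $\mathbb P\cN(\g)$.

Now let $\g$ be basic, with even group $G_{\rm ev}$ and $p$ as in \cite[Table 1]{WZ}. In type $D(2,1;a)$ we assume $a\in\mathbb F_p$. Let $Z$ be any algebra of even, central, $G_{\rm ev}$-invariant elements of $U(\g)$. For a character $\vartheta$ of $Z$, let $U_\chi^\vartheta$ be the corresponding generalized eigenspace in $U_\chi(\g)$, and let $\cV(\chi,\vartheta)$ be the union of the varieties of its modules.

\begin{theorem}\label{B}
Let $\g$ be basic, and put $\g_\chi=\{y\in\g\mid\chi([y,\g])=0\}$.
\begin{itemize}
\item[(1)] $\cV(\chi)=\cN(\g_\chi)$ for every $\chi\in\g_\bz^*$.
\item[(2)] If $\chi=(e,\cdot)$ with $e\in\g_\bz$ nilpotent, then $\cV(\chi,\vartheta)=\cV(0,\vartheta)\cap\g^e$.
\item[(3)] For such $\chi$, the varieties of the finite-dimensional modules over the reduced $W$-superalgebra $U_\chi(\g,e)$ are exactly the closed cones in $\cN(\g^e)$. The largest complexity of such a module is $\dim\cN(\g^e)$.
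\end{itemize}
\end{theorem}

For $\gl(m|n)$ the answer is explicit. In \S\ref{gl} the characters of the algebra $Z$ of Gelfand invariants are labelled by weights $\omega$ of $\mathfrak{sl}_p(\mathbb C)$. To each $x\in\cN(\g)$ we attach a dominant weight $\mu(x)$, read off from a Smith normal form associated with the action of $x$ on $k^{m|n}$.

\begin{theorem}\label{C}
Let $\g=\gl(m|n)$ and $\chi=(e,\cdot)$ with $e$ nilpotent. A nonzero $x\in\cN(\g)$ lies in $\cV(\chi,\omega)$ if and only if it centralizes $e$ and $\omega$ is a weight of the simple $\mathfrak{sl}_p(\mathbb C)$-module of highest weight $\mu(x)$.
\end{theorem}

This single condition contains both the orbit closures of \cite{NPV} in type $A$ and a modular form of the atypicality bound of Duflo--Serganova \cite{DS}.

The main step is a test for projectivity (Theorem \ref{detect}). For a module that is projective over $\g_\bz$, cohomology is computed by a complex over the Frobenius twist of $\g_\bo$. Each fibre of this complex is built from modules coinduced from the stabilizer of a single odd element. This replaces the reduction to Borel subalgebras, and it leads to a problem about commutative complete intersections. We do not treat higher Frobenius kernels.

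\subsection{} Section \ref{rank} introduces rank varieties, and Section \ref{test} proves the test for projectivity. Theorems \ref{A}, \ref{B} and \ref{C} are proved in Sections \ref{supp}, \ref{basic} and \ref{gl} respectively.

\subsection{} The field $k$ is algebraically closed of characteristic $p>2$, and $K$ always denotes an algebraically closed extension. For odd $y$ we write $y^2=\frac12[y,y]$, and $[y,y^2]=0$ is required also when $p=3$. Modules are $\mathbb Z_2$-graded, and $\Pi$ is the change of parity. Homomorphisms are even, but the spaces $\Hom$ and $\Ext$ include both parities. Modules over Lie superalgebras are finite-dimensional unless they are called arbitrary.

\section{Restricted Lie superalgebras and rank varieties}\label{rank}

This section recalls two known theorems and establishes the elementary properties of $\cV(M)$.

\subsection{Cohomology}\label{coh}
For $y\in\g_\bz$ put $\xi(y)=y^p-y^{[p]}\in U(\g)$, so that $U_\chi(\g)=U(\g)/(\xi(y)-\chi(y)^p)$. This algebra is Frobenius, and it is free over $U_\chi(\fa)$ for each restricted subalgebra $\fa$ \cite[\S2]{WZ}. Write $H^\bullet(\g,N)=\Ext^\bullet_{U_0(\g)}(k,N)$. Then $\Ext^\bullet_{U_\chi(\g)}(L,M)=H^\bullet(\g,L^*\otimes M)$. The algebra
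$$H(\g)=\bigoplus_{n\ge0}H^n(\g,k)_{\bar n}$$
is commutative, and the homogeneous classes outside it have square zero.

\begin{theorem}[\cite{Dr}]\label{fg}
The algebra $H(\g)$ is finitely generated. For finite-dimensional $N$, the $H(\g)$-module $H^\bullet(\g,N)$ is finitely generated.
\end{theorem}

Let $|\g|$ be the maximal spectrum of $H(\g)$. Let $|\g|_M$ be the support of $\Ext^\bullet(M,M)$, together with the origin. By the usual arguments one may replace $\Ext^\bullet(M,M)$ by $\Ext^\bullet(L,M)$, where $L$ is the sum of the simple $U_\chi(\g)$-modules, and $\dim|\g|_M$ is the complexity of $M$.

\begin{theorem}[\cite{FP1,Pe}]\label{even}
Let $\fl$ be a restricted Lie algebra and $N$ an arbitrary non-projective $U_0(\fl)$-module. There are $K$ and $0\ne y\in\fl_K$ with $y^{[p]}=0$ such that $N_K$ is not free over $K[y]/(y^p)$.
\end{theorem}

\subsection{The algebra $P$}
Following \cite{DK3,B2}, let $P=k[u,v]/(u^p+v^2)$. It is a Hopf superalgebra with $u$ even, $v$ odd and both primitive. For any $P$-module $N$, let $h(N)$ be the homology of \eqref{matrix} on $N\oplus N$. Call $N$ \emph{acyclic} if $h(N)=0$.

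The minimal resolution of $k$ is $\cdots\xrightarrow{\partial}P^2\xrightarrow{\partial}P^2\xrightarrow{(v,u)}P$. Hence
$$h(N)\cong\Ext^n_P(k,N)\qquad(n\ge2).$$
Free modules are acyclic, and a short exact sequence gives an exact triangle for $h$. If $v$ acts as zero on $N$, then $N$ is acyclic if and only if it is free over $k[u]/(u^p)$. If $u$ acts as zero, the same holds with $\Lambda:=P/uP=k[v]/(v^2)$.

The change of rings spectral sequence for $P\to\Lambda$ degenerates by a dimension count. Thus
\begin{equation}\label{HP}
\Ext^\bullet_P(k,k)=k[z]\oplus k[z]\lambda,
\end{equation}
where $z$ is the odd class of degree one inflated from $\Lambda$, and $\lambda$ is even of degree one.

For $0<j<p$ let $I_j=(u^j,v)\subset P$ and $J_j=P/I_j$. The tensor product statement below also appears in \cite{DK3,B2}; we include a short proof.

\begin{lemma}\label{P}
Let $M$ be a finite-dimensional $P$-module.
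\begin{itemize}
\item[(1)] If $0\to N\to F\to M\to0$ is exact with $F$ free of finite rank, then $N$ is the direct sum of a free module and $\bigoplus_{0<j<p}I_j^{\,n_j}$. The numbers $n_j$ depend only on $M$.
\item[(2)] For any $P$-module $X$, the module $M\otimes X$ is acyclic if and only if $M$ or $X$ is acyclic.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The $k[u]$-modules $N_\bz$ and $N_\bo$ are free, and $v^2=-u^p$. So the Smith normal form of $v:N_\bz\to N_\bo$ has diagonal entries $u^j$ with $0\le j\le p$. These give summands $P$ for $j=0$, $I_j$ for $0<j<p$, and $\Pi P$ for $j=p$. Independence of $F$ follows from Schanuel's lemma.

(2) The tensor product of a free module with $X$ is free. Hence $M\otimes X$ is acyclic if and only if $J_j\otimes X$ is acyclic whenever $n_j>0$. Both $J_j$ and $J_j^*$ have trivial composition factors, and $k$ is a summand of $J_j^*\otimes J_j$ because $p\nmid j$. Therefore $J_j\otimes X$ is acyclic if and only if $X$ is. Taking $X=k$ shows that $M$ is acyclic exactly when all $n_j$ vanish, and the claim follows.
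\end{proof}

\subsection{Rank varieties}
A point $x\in\cN(\g)$ makes every $U_\chi(\g)$-module into a $P$-module, compatibly with tensor products. This defines $h_x$ on arbitrary modules.

\begin{lemma}\label{elem}
The set $\cV(M)$ is a closed cone, and Theorem \ref{A}(3) holds. If $x\ne0$, then $h_x$ vanishes on arbitrary projective $U_\chi(\g)$-modules.
\end{lemma}

\begin{proof}
The condition $h_x(M)\ne0$ says that $\partial$ has rank less than $\dim M$, so it is closed. Replacing $x$ by $t\cdot x$ replaces $\partial$ by a conjugate of $t^p\partial$. The tensor product formula is Lemma \ref{P}(2).

Let $\fa$ be the restricted subalgebra generated by $x_0$ and $x_1$. If $x_1\ne0$, then $U_\chi(\fa)=P/fP$ for some $0\ne f\in k[u]$. If $x_1=0\ne x_0$, then $U_\chi(\fa)=P/vP$. Since $P$ is a domain, $U_\chi(\fa)$ is acyclic in both cases. Projective $U_\chi(\g)$-modules are projective over $U_\chi(\fa)$.
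\end{proof}

\section{The test for projectivity}\label{test}

In this section we show that the functors $h_x$ detect projectivity. We allow infinite-dimensional modules, since they are needed for Theorem \ref{A}(4).

\subsection{Some lemmas}

\begin{lemma}\label{fibre}
Let $A=k[a_1,\dots,a_r]$ with the $a_i$ of positive degree. Let $C$ be a non-negatively graded flat $A$-module with an $A$-linear differential of degree one. Suppose that $H^n(C)\ne0$ for infinitely many $n$, and that $C/A_+C$ lies in finitely many degrees. Then $H(C\otimes_AK)\ne0$ for some homomorphism $A\to K$ that does not kill $A_+$.
\end{lemma}

\begin{proof}
We use induction on $r$; the case $r=0$ cannot occur. If $C/a_1C$ has unbounded cohomology, apply the induction hypothesis to it. Otherwise $a_1$ acts bijectively on $H^\bullet(C)$ in large degrees. Then $H(C\otimes_AA')\ne0$ for $A'=A[a_1^{-1}]$.

Choose an ideal $I\subset A'$ maximal subject to $H(C\otimes_AA'/I)\ne0$. For $b\notin I$, tensor $C$ with
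$$0\to A'/(I:b)\xrightarrow{\,b\,}A'/I\to A'/(I+bA')\to0.$$
By maximality, $(I:b)=I$ and $b$ acts bijectively on $H(C\otimes_AA'/I)$. So $I$ is prime, and this homology is unchanged by passing to the fraction field of $A'/I$. Take $K$ to be an algebraic closure of that field.
\end{proof}

The next lemma is due to Avramov \cite{Av} for finitely generated modules; see \cite{AI} for the general case.

\begin{lemma}\label{hyper}
Let $Q=k[e_1,\dots,e_s]$, and let $f_1,\dots,f_r$ be a regular sequence in $(e_1,\dots,e_s)$. Let $N$ be any module over $R=Q/(f_1,\dots,f_r)$ with $\Ext^n_R(k,N)\ne0$ for infinitely many $n$. Then for some $K$ and some nonzero $K$-linear combination $f$ of the $f_j$, we have $\Ext^n_{Q_K/(f)}(K,N_K)\ne0$ for infinitely many $n$.
\end{lemma}

\begin{proof}
Write $f_j=\sum_i b_{ji}e_i$. By Tate's resolution \cite{T}, $\Ext^\bullet_R(k,N)$ is the cohomology of
$$k[a_1,\dots,a_r]\otimes\textstyle\bigwedge(\theta_1,\dots,\theta_s)\otimes N,\qquad
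D=\sum_ie_i\theta_i+\sum_{i,j}a_jb_{ji}\,\partial/\partial\theta_i,$$
with $\deg a_j=2$ and $\deg\theta_i=1$. Apply the same resolution to the single element $f=\sum c_jf_j\ne0$. It shows that the fibre at $a_j=c_j$ computes $\Ext^n_{Q_K/(f)}(K,N_K)$ for large $n$. Now use Lemma \ref{fibre}.
\end{proof}

We also need a standard form of imprimitivity (compare \cite{PS}). Put $\Coind_\fa^\g W=\Hom_{U_0(\fa)}(U_0(\g),W)$.

\begin{lemma}\label{imp}
Let $B$ be a finite-dimensional local supercommutative superalgebra with maximal ideal $\fn$. Suppose that $B$ is a restricted $\g$-module on which $\g$ acts by superderivations, and let $\fa=\{y\in\g\mid y\fn\subseteq\fn\}$. Then $B$ has a finite filtration by $\g$-stable ideals such that, for each quotient $X$, the natural map $X\to\Coind_\fa^\g(X/\fn X)$ is bijective.
\end{lemma}

\begin{proof}
By the PBW theorem, $O=\Coind_\fa^\g k$ is a local supercommutative superalgebra with cotangent space $(\g/\fa)^*$, and $\Coind_\fa^\g W$ is a free $O$-module with fibre $W$. The equivariant homomorphism $B\to O$ is surjective on cotangent spaces, by the definition of $\fa$. Hence it is surjective. Its kernel $I$ is nilpotent.

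For $X=I^j/I^{j+1}$, the map in the statement is $O$-linear, has free target, and is an isomorphism on fibres. So it is bijective.
\end{proof}

\subsection{The relative Koszul complex}\label{kos}
Let $y_i$ be a basis of $\g_\bo$, with dual basis $\eta_i$. Let $S=k[\eta_i]$ be the ordinary polynomial ring of functions on $\g_\bo$. For an arbitrary restricted module $N$ put
$$C(N)=(S\otimes N)^{\g_\bz},\qquad D=\sum_i\eta_i\otimes y_i.$$
The identity $[[y,y],y]=0$ says that
\begin{equation}\label{jac}
\sum_{i,j}\eta_i\eta_j\,[y_i,y_j]\ \text{ acts as zero on }S.
\end{equation}
Since $D^2=\frac12\sum\eta_i\eta_j\otimes[y_i,y_j]$, it follows that $D^2=0$ on $C(N)$.

We have $C(N)=\Hom_{U_0(\g)}(B_\bullet,N)$, where
$$B_n=U_0(\g)\otimes_{U_0(\g_\bz)}(S^n)^*,\qquad d(w\otimes\gamma)=\sum_iwy_i\otimes\eta_i\gamma.$$
Filter $B_\bullet$ by the number of odd factors. The associated graded complex is the Koszul resolution of $k$ over $\bigwedge\g_\bo$, so $B_\bullet$ resolves $k$. If $N$ is projective over $U_0(\g_\bz)$, it is also injective there, and so $\Ext^{>0}_{U_0(\g)}(B_n,N)=0$. For such $N$ we conclude that
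\begin{equation}\label{rel}
H^\bullet(\g,N)=H^\bullet(C(N)).
\end{equation}

\subsection{The detection theorem}

\begin{theorem}\label{detect}
Let $M$ be an arbitrary non-projective $U_\chi(\g)$-module. There are $K$ and $0\ne x\in\cN(\g_K)$ with $h_x(M_K)\ne0$. If $M$ is finite-dimensional, one can take $K=k$.
\end{theorem}

\begin{proof}
The last assertion follows from the first and the Nullstellensatz, since $\cV(M)$ is defined by a rank condition.

As $U_\chi(\g)$ is self-injective, $M$ has infinite injective dimension. So there is a simple module $L$ such that $N=L^*\otimes M$ has $H^n(\g,N)\ne0$ for infinitely many $n$. By Lemma \ref{P}(2) it suffices to find $x\ne0$ with $h_x(N_K)\ne0$. If $N$ is not projective over $U_0(\g_\bz)$, Theorem \ref{even} supplies a point $(y,0)$. So assume that $N$ is projective over $U_0(\g_\bz)$. We shall extend the field three times, and keep the same notation each time.

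\smallskip
\emph{Step 1: reduction to one odd element.}
Let $A=k[\eta_i^p]\subseteq S^{\g_\bz}$. There is a natural isomorphism $(X\otimes U_0(\g_\bz))^{\g_\bz}\cong X$ for restricted $\g_\bz$-modules $X$, and $N$ is a summand of a free module. Hence the functor $(-\otimes N)^{\g_\bz}$ is exact and commutes with base change in $A$, and $C(N)$ is flat over $A$.

By \eqref{rel} and Lemma \ref{fibre}, after extending the field there is $y=\sum c_iy_i\ne0$ such that
$$(B\otimes N)^{\g_\bz},\qquad B=S/\big((\eta_i-c_i)^p\big),$$
is not exact under $D$. The stabilizer in $\g_\bz$ of the maximal ideal $\fn$ of $B$ is the centralizer $\fl$ of $y$.

The filtration of Lemma \ref{imp} consists of ideals, so it induces a filtration by $D$-stable subspaces. For a quotient $X$ put $W=X/\fn X$. Frobenius reciprocity gives $(X\otimes N)^{\g_\bz}\cong(W\otimes N)^\fl$. Since $\eta_i$ acts on $W$ by $c_i$, the operator $D$ becomes $1\otimes y$. Therefore
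\begin{equation}\label{step1}
(W\otimes N)^\fl\ \text{ is not exact under }1\otimes y
\end{equation}
for at least one such $W$. Put $q=y^2$, a central element of $\fl$. The operator in \eqref{jac} induces $2q$ on $W$. So $q$ acts on $W$ as zero.

\smallskip
\emph{Step 2: reduction to an abelian even part.}
Let $\fc$ be the restricted subalgebra generated by $q$. It is central in $\fl$ and acts trivially on $W$. Taking $\fc$-invariants preserves injectives, so $N^\fc$ is an injective $U_0(\fl/\fc)$-module. The element $y$ acts on it as a square-zero endomorphism, and the complex in \eqref{step1} is $\Hom_{\fl/\fc}(W^*,N^\fc)$.

We claim that, after extending the field, there is an abelian restricted subalgebra $\fa$ with $\fc\subseteq\fa\subseteq\fl$ such that $N^\fa$ is not exact under $y$. If $N^\fc$ is not exact, take $\fa=\fc$. Otherwise, let $Y$ be the kernel of $y$ on $N^\fc$. There is an exact sequence
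\begin{equation}\label{YY}
0\to Y\to N^\fc\xrightarrow{\,y\,}Y\to0.
\end{equation}
By \eqref{step1} it does not split over $\fl/\fc$, so $Y$ is not injective, and hence not projective. Theorem \ref{even} gives $0\ne w\in\fl/\fc$ with $w^{[p]}=0$ such that $Y$ is not free over $k[w]/(w^p)$.

Let $\fa$ be the preimage of $kw$. It is abelian because $\fc$ is central. Taking $w$-invariants in \eqref{YY} identifies the homology of $y$ on $N^\fa$ with $\Ext^1_{k[w]/(w^p)}(k,Y)$, which is nonzero. This proves the claim.

\smallskip
\emph{Step 3: passage to a hypersurface.}
Apply \eqref{rel} to the restricted subalgebra $\fa\oplus ky$. With $R=U_0(\fa\oplus ky)$, we get $\Ext^n_R(k,N)\ne0$ for all $n\ge1$. Forgetting parity, $R$ is commutative. It is the quotient of the polynomial ring $Q=S(\fa)[y]$ by the regular sequence formed by $y^2-q$ and the $\xi(e_i)$, where $e_i$ is a basis of $\fa$.

By Lemma \ref{hyper}, after extending the field there is
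$$f=\xi(x_0)+b^2(y^2-q),\qquad 0\ne(x_0,b)\in\fa\times k,$$
with $\Ext^n_{Q/(f)}(k,N)\ne0$ for infinitely many $n$. Then $Q/(f)$ is singular at the origin, so the linear part of $f$ vanishes. This says that $x_0^{[p]}+b^2q=0$. Thus $x=(x_0,by)$ is a nonzero point of $\cN(\g)$, and $f=x_0^p+(by)^2$.

Now $Q/(f)$ is a polynomial ring over $R_0$, where $R_0$ is $P$ if $x_0$ and $b$ are both nonzero, $k[x_0]/(x_0^p)$ if $b=0$, and $k[y]/(y^2)$ if $x_0=0$. Suppose $h_x(N)=0$. In each case $\Ext^n_{R_0}(k,N)=0$ for large $n$. Adjoining finitely many polynomial variables preserves this, so $\Ext^n_{Q/(f)}(k,N)=0$ for large $n$. This contradiction completes the proof.
\end{proof}

\section{The support theory of restricted Lie superalgebras}\label{supp}

We now compare rank varieties with cohomology and prove Theorem \ref{A}.

\subsection{The map $\Psi$}
By \eqref{HP}, a point $x\in\cN(\g)$ induces a graded homomorphism $x^*:H(\g)\to k[z]$. Setting $z=1$ defines $\Psi(x)\in|\g|$. For $\zeta$ of degree $n$ we have
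$$\zeta(\Psi(t\cdot x))=t^{pn}\zeta(\Psi(x)),$$
so $\Psi$ maps $k^\times$-orbits onto $k^\times$-orbits. We recall the construction of the classes used in \cite{Dr,DK1}.

\begin{lemma}\label{linear}
For $f\in\g_\bz^*$ and $\varphi\in\g_\bo^*$ there are classes $\alpha_f\in H^2(\g,k)_\bz$ and $\beta_\varphi\in H^p(\g,k)_\bo$ with
$$\alpha_f(\Psi(x))=c\,f(x_0)^p,\qquad\beta_\varphi(\Psi(x))=c'\varphi(x_1)^p,$$
where $c,c'$ are nonzero constants. They restrict to zero on every restricted subalgebra on which $f$, respectively $\varphi$, vanishes.
\end{lemma}

\begin{proof}
Let $I$ be the kernel of $U(\g)\to U_0(\g)$, and let $U^+$ be the augmentation ideal of $U(\g)$. The functional $\xi(y)\mapsto f(y)^p$ on $I/IU^+$ defines a square-zero extension of $U_0(\g)$ by $k$. Let $\alpha_f$ be its class. The map $P\to U_0(\g)$ lifts to $k[u,v]\to U(\g)$, and the lift sends $u^p+v^2$ to $\xi(x_0)$. So $x^*\alpha_f$ is $f(x_0)^p$ times the class of the extension
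$$k[u,v]\big/(u,v)(u^p+v^2)\longrightarrow P.$$
This extension does not split, so its class is a nonzero multiple of $z^2$.

Let $\beta_\varphi$ be the class of the cocycle $\varphi^p\in(S^p)^{\g_\bz}=\Hom_{U_0(\g)}(B_p,k)$. Let $\gamma_n\in(S^n)^*$ be evaluation at $x_1$. Then $x_0$ kills $1\otimes\gamma_n$, and $d(1\otimes\gamma_n)=x_1\otimes\gamma_{n-1}$. So these elements define a map of complexes of $P$-modules from $\cdots\xrightarrow{v}\Lambda\xrightarrow{v}\Lambda$ to $B_\bullet$. It gives $x^*\beta_\varphi=\pm\varphi(x_1)^pz^p$.

Both constructions commute with restriction to subalgebras.
\end{proof}

For $0\ne\zeta\in H^{2n}(\g,k)_\bz$ with $n\ge1$, let $L_\zeta$ be Carlson's module, the kernel of a representing map $\Omega^{2n}k\to k$.

\begin{lemma}\label{carlson}
$\cV(L_\zeta)=\{x\in\cN(\g)\mid\zeta(\Psi(x))=0\}$.
\end{lemma}

\begin{proof}
Let $x\ne0$. By Lemma \ref{elem}, the connecting maps identify $\Ext_P^{i}(k,k)$ with $\Ext_P^{i+2n}(k,\Omega^{2n}k)$ for $i\ge2$. The map induced by $\zeta$ then becomes multiplication by $x^*\zeta=\zeta(\Psi(x))z^{2n}$. By \eqref{HP}, it is bijective exactly when $\zeta(\Psi(x))\ne0$.
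\end{proof}

\subsection{Proof of Theorem \ref{A}(1) and (2)}
Lemma \ref{linear} shows that $\Psi$ is injective. We prove that $\Psi(\cV(M))=|\g|_M$ by means of the exact sequence
\begin{equation}\label{seq}
0\to M\otimes L_\zeta\to M\otimes\Omega^{2n}k\to M\to0.
\end{equation}
The square of a homogeneous element of $H(\g)$ has even degree and even parity. So classes $\zeta$ as above suffice to define all closed cones in $|\g|$.

Let $0\ne x\in\cV(M)$, and suppose that $\zeta$ annihilates $\Ext^\bullet(M,M)$. The surjection in \eqref{seq} factors through a projective module, so it induces zero on $h_x$. Hence $h_x(M\otimes L_\zeta)\ne0$, and $\zeta(\Psi(x))=0$ by Lemmas \ref{elem} and \ref{carlson}. Thus $\Psi(x)\in|\g|_M$.

Conversely, let $0\ne\mathfrak p\in|\g|_M$, and suppose $\zeta(\mathfrak p)=0$. Let $L$ be the sum of the simple modules. By \eqref{seq}, the cokernel of $\zeta$ on $\Ext^\bullet(L,M)$ embeds, in large degrees, into $\Ext^\bullet(L,M\otimes L_\zeta)$. Nakayama's lemma and Theorem \ref{fg} give $\mathfrak p\in|\g|_{M\otimes L_\zeta}$.

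Choose $\zeta_1,\dots,\zeta_r$ with common zero set $k^\times\mathfrak p\cup\{0\}$. Repeating the last argument shows that $M\otimes L_{\zeta_1}\otimes\dots\otimes L_{\zeta_r}$ is not projective. By Theorem \ref{detect}, its rank variety contains a point $x\ne0$. Then $x\in\cV(M)$ and $\Psi(x)\in k^\times\mathfrak p$. After rescaling $x$ we have $\Psi(x)=\mathfrak p$, as required.

Taking $M=k$ shows that $\Psi$ is bijective. The classes $\alpha_f$ and $\beta_\varphi$, for $f$ and $\varphi$ running through bases, define a morphism $\Phi$ from $|\g|$ to an affine space. By Lemma \ref{linear}, $\Phi\Psi$ is a homeomorphism onto a closed subset, so $\Phi$ is a bijection onto that subset. As $\Phi$ is graded and $\Phi^{-1}(0)=0$, it is finite, hence closed. Therefore $\Phi$ and $\Psi$ are homeomorphisms onto their images. The other statements in (2) follow from Theorem \ref{detect}, Lemma \ref{elem} and \S\ref{coh}.\qed

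\subsection{Proof of Theorem \ref{A}(4)}\label{thick}
We follow the method of Benson, Carlson and Rickard \cite{BCR}. If $L$ is the sum of the simple $U_\chi(\g)$-modules, then $\cV(L)=\cV(\chi)$. By part (1) and Lemma \ref{carlson}, every closed cone in $\cV(\chi)$ is the variety of a module $L\otimes L_{\zeta_1}\otimes\dots\otimes L_{\zeta_r}$.

Write $\langle N\rangle$ for the smallest subcategory of the kind in (4) that contains $N$. The modules whose varieties lie in a given specialization-closed set form such a subcategory, by Lemma \ref{elem}. So it remains to prove that $\cV(M)\subseteq\cV(N)$ implies $M\in\langle N\rangle$.

First let $\chi=0$. In the stable category of arbitrary modules there is a triangle $E\to k\to F$, with $E$ in the localizing subcategory generated by $\langle N\rangle$ and $F\otimes N=0$; see \cite{BF}. Let $0\ne x\in\cN(\g_K)$. If $h_x(M_K)\ne0$, then $h_x(N_K)\ne0$ by the Nullstellensatz, and so $h_x(F_K)=0$ by Lemma \ref{P}(2). By the same lemma, $h_x((M\otimes F)_K)=0$ for every such $x$. Theorem \ref{detect} now gives $M\otimes F=0$. So $M\cong M\otimes E$ lies in the localizing subcategory generated by $\langle N\rangle$. Since $M$ is compact, it lies in $\langle N\rangle$.

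For general $\chi$, the module $M$ is a summand of $M\otimes M^*\otimes M$. Hence $\cV(M\otimes M^*)=\cV(M)$, and likewise for $N$. By the first case, $M\otimes M^*\in\langle N\otimes N^*\rangle$. Tensoring with $M$ takes $\langle N\otimes N^*\rangle$ into $\langle N\rangle$, because $N^*\otimes M$ is restricted. Thus $M\in\langle N\rangle$.\qed

\section{Basic Lie superalgebras and reduced $W$-superalgebras}\label{basic}

In this section $\g$ is as in Theorem \ref{B}. We compute $\cV(\chi)$ from the adjoint action on $U_\chi(\g)$. For Lie algebras, the use of Mil'ner's map for such questions goes back to Friedlander--Parshall \cite{FP2} and Gordon--Premet \cite{GP}, and we adapt their idea.

\subsection{The adjoint representation}

\begin{lemma}\label{compl}
There is an embedding $\g\subseteq\gl(V)$ of restricted Lie superalgebras such that $\g$ has a $\g$-stable graded complement.
\end{lemma}

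\begin{proof}
For $\gl$, $\mathfrak{sl}$ and $\mathfrak{osp}$, use the natural module. The complement is, respectively, zero, the scalars (recall that $p\nmid m-n$), and the space of self-adjoint operators.

The exceptional algebras are simple. So it suffices to find a restricted module with nonzero supertrace form, and to take the orthogonal complement of $\g$. For $F(4)$ and $G(3)$ use the adjoint module. On the coroot of the $\mathfrak{sl}_2$ factor its form takes the values $8-16$ and $8-14$.

For $D(2,1;a)$, choose an integer $0<r<p-1$ representing $a$. Write $\g_\bo=U_1\otimes U_2\otimes U_3$, where the $U_i$ are planes with symplectic forms $\psi$. The bracket of $u_1\otimes u_2\otimes u_3$ and $v_1\otimes v_2\otimes v_3$ is
$$-(r+1)\psi_2\psi_3\,u_1v_1+r\,\psi_1\psi_3\,u_2v_2+\psi_1\psi_2\,u_3v_3,\qquad\psi_i=\psi(u_i,v_i).$$
Here $uv\in S^2U_i$ acts on $U_i$ as $\psi(u,\cdot)v+\psi(v,\cdot)u$. Let $\partial_u$ be the derivation of $S(U_3)$ extending $\psi(u,\cdot)$. On $V=(U_1\otimes S^{r-1}U_3)\oplus(U_2\otimes S^rU_3)$, let $u_1\otimes u_2\otimes u_3$ act by
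$$b\otimes f\mapsto\psi(u_1,b)\,u_2\otimes u_3f,\qquad b'\otimes f'\mapsto-2\psi(u_2,b')\,u_1\otimes\partial_{u_3}f'$$
on the first and second summands. The anticommutator of two such operators is the displayed bracket. This follows by expanding, using that $v\partial_u-u\partial_v$ acts on $S^j(U_i)$ as $j\psi(u,v)$. So $V$ is a restricted module. On $\mathfrak{sl}(U_1)$ its supertrace form is $\pm r$ times the trace form of $U_1$, which is nonzero.
\end{proof}

\begin{lemma}\label{milner}
There is an isomorphism $\beta:U(\g)\to S(\g)$ of adjoint modules such that $\beta(\xi(y)w)=y^p\beta(w)$ for $y\in\g_\bz$ and $w\in U(\g)$. Here $S(\g)$ is the supersymmetric algebra.
\end{lemma}

\begin{proof}
Let $E=\End V$, and let $\pi:E\to\g$ be an equivariant projection. For $y\in E$, let $m_y$ be multiplication by $y$ in $S(E)$. Let $D_y$ be the superderivation of $S(E)$ extending $y'\mapsto yy'$. Then $[D_y,m_{y'}]=m_{yy'}$, so $\rho(y)=m_y+D_y$ is a representation of $\gl(V)$. For even $y$, Jacobson's formula gives
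$$\rho(y)^p=m_y^p+D_y^p+m_{D_y^{p-1}(y)}=m_y^p+\rho(y^{[p]}).$$
Put $\beta(w)=S(\pi)(\rho(w)1)$. The displayed identity gives the formula for $\beta(\xi(y)w)$. The map is equivariant, since $[\ad y,\rho(y')]=\rho([y,y'])$ and $\ad y$ kills $1$. It is filtered and induces the identity on associated graded spaces, so it is bijective.
\end{proof}

In particular, $U_\chi(\g)\cong S_\chi(\g):=S(\g)/(y^p-\chi(y)^p\mid y\in\g_\bz)$ as adjoint modules. Extend $\chi$ by zero on $\g_\bo$. Translation gives an isomorphism of $\g_\chi$-modules
\begin{equation}\label{transl}
S_0(\g)\longrightarrow S_\chi(\g),\qquad y\mapsto y-\chi(y).
\end{equation}

\begin{lemma}\label{adj}
Let $B$ be a graded two-sided direct summand of the algebra $U_\chi(\g)$. The union of the varieties of all $B$-modules is the variety $\cV(B^{\rm ad})$ of the adjoint module.
\end{lemma}

\begin{proof}
A $B$-module $M$ is a retract of $B^{\rm ad}\otimes M$, via $m\mapsto1_B\otimes m$ and the action map. So $\cV(M)\subseteq\cV(B^{\rm ad})$. Conversely, the composition factors of the bimodule $B$ are summands of modules $L\otimes L'^*$ with $L,L'$ simple $B$-modules. Hence $\cV(B^{\rm ad})\subseteq\bigcup_L\cV(L)$.
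\end{proof}

\subsection{Proof of Theorem \ref{B}(1)}
By the last two lemmas, $\cV(\chi)=\cV(S_\chi(\g))$. By \eqref{transl}, the trivial module is a $\g_\chi$-summand of $S_\chi(\g)$. So $\cN(\g_\chi)\subseteq\cV(\chi)$.

The algebra $S_\chi(\g)$ is local, and the stabilizer of its maximal ideal is $\g_\chi$. By Lemma \ref{imp}, it is filtered by modules $X=\Coind_{\g_\chi}^\g W$. The algebra $H(\g)$ acts on $\Ext^\bullet_{U_0(\g)}(X,X)=\Ext^\bullet_{U_0(\g_\chi)}(X,W)$ through restriction to $\g_\chi$. So $\alpha_f$ and $\beta_\varphi$ act as zero whenever $f$ and $\varphi$ vanish on $\g_\chi$. Theorem \ref{A}(2) and Lemma \ref{linear} now give $\cV(X)\subseteq\g_\chi$.\qed

\subsection{Proof of Theorem \ref{B}(2)}
Here $\g_\chi=\g^e$. By part (1) and Lemma \ref{adj}, it suffices to prove, for the adjoint action, that
\begin{equation}\label{const}
\dim h_x(U_\chi^\vartheta)=\dim h_x(U_0^\vartheta)\qquad\text{for all }x\in\cN(\g^e).
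\end{equation}
Consider the family $\mathcal U=U(\g)[s]/(\xi(y)-s^p\chi(y)^p)$, whose fibres are the algebras $U_{s\chi}(\g)$. Lemma \ref{milner} and translation by $s\chi$ identify $\mathcal U$ with $S_0(\g)\otimes k[s]$ as a module over $\g^e$ and $k[s]$. Hence $h_x(\mathcal U)$ is free over $k[s]$, with fibres $h_x(U_{s\chi}(\g))$.

Each $c\in Z$ acts $k[s]$-linearly on $h_x(\mathcal U)$. There is a cocharacter of $G_{\rm ev}$ for which $e$ has weight $2$ \cite[\S3]{WZ}. It fixes $c$, and it identifies $U_{s\chi}(\g)$ with $U_\chi(\g)$ for every $s\ne0$. So for $s\ne0$ the roots of the characteristic polynomial of $c$ on $h_x(U_{s\chi}(\g))$ lie in a fixed finite set. This polynomial depends polynomially on $s$, and is therefore constant.

Choose $c$ to separate the finitely many characters of $Z$ that occur in $U_\chi(\g)$ or $U_0(\g)$. Comparing $s=0$ with $s=1$ gives \eqref{const}.\qed

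\subsection{Reduced $W$-superalgebras}
Let $\g=\bigoplus\g(i)$ be the grading attached to $e$. Let $\fm$ be the sum of the $\g(i)$ with $i\le-2$ and a maximal graded subspace of $\g(-1)$ that is isotropic for $\chi([\cdot,\cdot])$. Recall that
$$U_\chi(\g,e)=\End_\g\big(U_\chi(\g)\otimes_{U_\chi(\fm)}k_\chi\big)^{\rm op}.$$
By \cite[Theorem 4.4]{WZ} and \cite[Theorem 2.24]{ZS}, the functor of Whittaker vectors $M\mapsto M^\fm$ is an equivalence from $U_\chi(\g)$-modules to $U_\chi(\g,e)$-modules. We define the variety of $M^\fm$ to be $\cV(M)$.

Complexity is invariant under this equivalence. So Theorem \ref{B}(3) follows from part (1), Theorem \ref{A}(2) and the first paragraph of \S\ref{thick}. Thus $U_\chi(\g,e)$ has the same support variety as $U_0(\g^e)$, for either parity of $\dim\g(-1)_\bo$.

\begin{rem}
Let $\eta\in\g_\bz^*$ agree with $\chi$ on $\fm$. Then $\fm\cap\g_\eta=0$, as one sees by pairing the highest homogeneous component of an element of $\fm$, say of degree $-i$, with $\g(i-2)$. Theorems \ref{B}(1) and \ref{detect} therefore show that every $U_\eta(\g)$-module is projective, hence free, over the local algebra $U_\eta(\fm)$. This recovers \cite[Proposition 4.2]{WZ} and \cite[Lemma 2.22]{ZS} by the route Premet took for Lie algebras.
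\end{rem}

\section{The general linear case}\label{gl}

Let $\g=\gl(V)$. A point of $\cN(\g)$ is the same thing as a $P$-module structure on $V$. We show that the central characters supported at such a point are unchanged when $V$ is modified by acyclic modules. This reduces Theorem \ref{C} to a single Jordan block.

\subsection{Central characters}
Choose a homogeneous basis $v_i$ of $V$, and put $s_i=(-1)^{|v_i|}$. The tensor $t=\sum s_jE_{ij}\otimes E_{ji}$ commutes with $\g$ on $M\otimes V$. The partial supertrace of $t^r$ over $V$ is the action on $M$ of the Gelfand invariant $c_r\in U(\g)$. Let $Z$ be generated by the $c_r$, $r\ge0$.

On a module of highest weight $(\lambda_i)$ one has the Perelomov--Popov formula
\begin{equation}\label{PP}
1+\sum_{r\ge0}c_rw^{-r-1}=\prod_i\frac{w-a_i+s_i}{w-a_i},\qquad a_i=s_i\lambda_i-\sum_{j<i}s_j
\end{equation}
(compare \cite{Sch}). To see this, let $m$ be an even highest weight vector, and let $g_i$ be the coefficient of $m\otimes v_i$ in $(w-t)^{-1}(m\otimes v_i)$. We have
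$$t(m\otimes v_i)=s_i\lambda_i\,m\otimes v_i+\sum_{j<i}s_j\big(E_{ij}(m\otimes v_j)-m\otimes v_i\big).$$
Hence $(w-a_i)g_i=1+\sum_{j<i}s_jg_j$, and \eqref{PP} follows by induction.

Let $\varepsilon_c$, $c\in\mathbb F_p$, be the weights of the natural module of $\mathfrak{sl}_p(\mathbb C)$. For a simple restricted module the $a_i$ lie in $\mathbb F_p$. We give it the \emph{label}
$$\omega=\sum_{s_i=1}\varepsilon_{a_i}-\sum_{s_i=-1}\varepsilon_{a_i+1}$$
(compare \cite{Ku}). If $\omega=\sum\omega_c\varepsilon_c$, the function \eqref{PP} vanishes at $c$ to order $\omega_{c+1}-\omega_c$. So labels correspond exactly to the characters of $Z$ on simple restricted modules. By \eqref{const} with $x=0$, the same characters occur for every nilpotent $\chi$.

For a finite-dimensional $P$-module $V$, corresponding to $x\in\cN(\gl(V))$, define
$$\mu(x)=\sum_{0<j<p}n_j\varpi_j.$$
The $n_j$ are those of Lemma \ref{P}(1), and the $\varpi_j$ are the fundamental weights. Let $\Sigma(V)$ be the set of labels of the simple restricted $\gl(V)$-modules $M$ with $h_x(M)\ne0$.

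Tensoring with powers of the supertrace character shows that $\Sigma(V)$ is stable under the rotation $\varepsilon_c\mapsto\varepsilon_{c+1}$. For a fixed $\omega$, the set of $x$ with $\omega\in\Sigma(V)$ is closed and $G_{\rm ev}$-stable.

\subsection{Three lemmas}

\begin{lemma}\label{levi}
$\Sigma(V'\oplus V'')=\Sigma(V')+\Sigma(V'')$.
\end{lemma}

\begin{proof}
The point $x$ lies in $\fl=\gl(V')\oplus\gl(V'')$. Write $\g=\fn^-\oplus\fl\oplus\fn$, graded in degrees $-1,0,1$. For $c\in Z$, let $c_\fl$ be its projection to $U(\fl)$, which is central there.

A simple restricted $\fl$-module has the form $N=N'\boxtimes N''$. By \eqref{PP}, the map $c\mapsto c_\fl$ gives it a character of $Z$ whose label is the label of $N'$ plus a fixed rotation of the label of $N''$. By Lemma \ref{P}(2), $h_x(N)\ne0$ exactly when $h_x(N')$ and $h_x(N'')$ are both nonzero.

Suppose $h_x(N)\ne0$. The restricted $\g$-module induced from $\fl\oplus\fn$ has this character of $Z$, and it contains $N$ as an $\fl$-summand. So one of its composition factors has $h_x\ne0$. This gives the inclusion $\supseteq$.

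Conversely, let $M$ be simple with $h_x(M)\ne0$. As a highest weight module, it has a compatible grading $M=\bigoplus M_i$. Let $i$ be maximal with $h_x(M_i)\ne0$. The element $c-c_\fl$ is an $\fl$-invariant of
$$\bigoplus_{d>0}T_{-d}\otimes U_0(\fn)_d,\qquad T=U_0(\fn^-\oplus\fl).$$
So its action on $M_i$ factors, through $\fl$-homomorphisms, through $\bigoplus_{d>0}T_{-d}\otimes M_{i+d}$. The latter module is acyclic by Lemma \ref{P}(2). Thus $c$ and $c_\fl$ agree on $h_x(M_i)$.

It follows that the generalized eigenspace of the $c_\fl$ in $M_i$ for the character of $M$ is not acyclic. It has a composition factor $N$ with $h_x(N)\ne0$. This gives the other inclusion.
\end{proof}

\begin{lemma}\label{stable}
If $V$ is acyclic, then $\Sigma(V)=\{0\}$. If $f:V'\to V$ is a surjection of finite-dimensional $P$-modules with acyclic kernel, then $\Sigma(V')=\Sigma(V)$.
\end{lemma}

\begin{proof}
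The action of $c_r$ on $M$ factors through $M\otimes V\otimes V^*$. If $V$ is acyclic, $c_r$ therefore acts as zero on $h_x(M)$. So $h_x(M)\ne0$ forces \eqref{PP} to equal $1$, and the label to be $0$. The trivial module shows that $0\in\Sigma(V)$.

For an exact sequence $0\to V_1\to V_2\to V_3\to0$, the point given by $V_1\oplus V_3$ lies in the closure of the $G_{\rm ev}$-orbit of the point given by $V_2$. With Lemma \ref{levi} this gives
\begin{equation}\label{degen}
\Sigma(V_2)\subseteq\Sigma(V_1)+\Sigma(V_3).
\end{equation}
In particular $\Sigma(V')\subseteq\Sigma(V)$.

For the reverse inclusion, take the embedding $\iota$ of $V'$ in the acyclic module $A=V'\otimes\Pi\Lambda$. The injection $(f,\iota):V'\to V\oplus A$ is an isomorphism on $h$, so its cokernel is acyclic. By Lemma \ref{levi} and \eqref{degen}, $\Sigma(V)=\Sigma(V\oplus A)\subseteq\Sigma(V')$.
\end{proof}

\begin{lemma}\label{block}
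For $0<j<p$, the set $\Sigma(J_j)$ is the set of weights of $\bigwedge^j\mathbb C^p$.
\end{lemma}

\begin{proof}
Here $\g=\gl_j$ and $x=(x_0,0)$ with $x_0$ regular nilpotent. We must show that $\sum\varepsilon_{a_i}$ lies in $\Sigma(J_j)$ exactly when the $a_i$ are distinct.

If they are distinct, lift and reorder them so that $p>a_1>\dots>a_j\ge0$. The corresponding induced module $H^0(\lambda)$ has dimension prime to $p$, by Weyl's formula. So it is not acyclic.

Otherwise, consider any dominant $\lambda$ with this label. The set of roots $\alpha$ with $p\mid\langle\lambda+\rho,\alpha^\vee\rangle$ is nonempty. By \cite[Theorem 6.2.1]{NPV}, the support of $H^0(\lambda)$ is $GL_j\cdot\mathfrak u$, where $\mathfrak u$ is the nilradical of a parabolic subalgebra with Levi root system conjugate to this set. This support contains no regular nilpotent element, so $H^0(\lambda)$ is acyclic.

All composition factors of $H^0(\lambda)$ have the same character of $Z$. By induction on $\lambda$, all simple $GL_j$-modules with this character are acyclic. These include all simple restricted $\gl_j$-modules with this label.
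\end{proof}

\subsection{Proof of Theorem \ref{C}}
Choose $0\to N\to F\to V\to0$ as in Lemma \ref{P}(1), and put $J=\bigoplus J_j^{\,n_j}$. That lemma also gives an exact sequence $0\to N\to F'\to J\to0$ with $F'$ free. Let $W$ be the pushout of $F$ and $F'$ over $N$, so that $W/F'\cong V$ and $W/F\cong J$.

Choose $0\ne f\in k[u]$ that kills $V$. Then $fF\subseteq N$, and $W/fF$ is finite-dimensional. It maps onto $V$ and onto $J$, with kernels $F'/fF$ and $F/fF$. These are quotients of free modules by free submodules, so they are acyclic. The three lemmas give
$$\Sigma(V)=\Sigma(W/fF)=\Sigma(J)=\text{the set of weights of }\textstyle\bigotimes_j\big(\bigwedge^j\mathbb C^p\big)^{\otimes n_j}.$$
This tensor product has the same set of weights as the simple module of highest weight $\mu(x)$. This proves the theorem for $\chi=0$, and the general case follows from Theorem \ref{B}(2).\qed

\begin{rem}
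(1) Let $x=(0,x_1)\in\cN(\gl(m|n))$ with $x_1$ of rank $r>0$. Then $\mu(x)=(m-r)\varpi_1+(n-r)\varpi_{p-1}$. So $x\in\cV(0,\omega)$ exactly when $\omega$ is a sum of $m-r$ weights $\varepsilon_c$ minus a sum of $n-r$ such weights. This is the modular form of the condition in \cite{DS} that the atypicality be at least $r$.

(2) For $\gl(1|1)$, the variety $\cN(\g)$ is the surface $a^p+bc=0$, where $x_0=a\cdot1$ and $x_1=bE_{12}+cE_{21}$. Take a module whose variety is the closure of a $k^\times$-orbit with $abc\ne0$. It is not projective, but it is projective over $\g_\bz$ and free over every nonzero odd element of square zero. So pairs with both components nonzero are needed already in the smallest example.
\end{rem}

\end{document}
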